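\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\eps{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{The continuum limit of the Calogero--Moser system}
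\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the focusing continuum Calogero--Moser model is the continuum limit of the Calogero--Moser particle system. Given $N$ particles per period, sampled from any smooth positive density and any smooth velocity, each particle follows a flow line of the continuum model with error $O(N^{-\infty})$, up to an explicit time that lies strictly beyond the formation of shocks. For subsonic data, this persists for longer than any power of $N$. If the data are also analytic, the error is exponentially small for an exponentially long time.
\end{abstract}

\maketitle

\section{Introduction}\label{S:1}

We are concerned with the relation between the Calogero--Moser particle system \cite{Calogero,Moser,Sutherland}
\begin{equation}\label{CM}\tag{CM}
\ddot x_j=\sum_{k\neq j}\frac{8}{(x_j-x_k)^3}
\end{equation}
and the focusing continuum Calogero--Moser model
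\begin{equation}\label{CCM}\tag{CCM}
i\partial_t q=-q''+2iq\,C_+\bigl(|q|^2\bigr)'.
\end{equation}
Here $q(t,x)$ is complex-valued and $C_+$ is the projection onto nonnegative frequencies. The factor $8$ merely fixes the unit of time.

The second equation owes its name to the work of Abanov, Bettelheim, and Wiegmann \cite{ABW}, who obtained it from the first by formally sending the number of particles to infinity; see also \cite{Poly,SAX}. In their dictionary, each particle has mass $2\pi$, and the density and velocity of the gas are
\begin{equation}\label{dictionary}
\rho:=|q|^2 \qtq{and} V:=2\Im(q'/q)-|q|^2 .
\end{equation}
These obey $\partial_t\rho+(\rho V)'=0$. We refer to solutions of $\dot y=V(t,y)$ as \emph{flow lines}. The mass between two flow lines does not change with time.

The equation \eqref{CCM} has since acquired a substantial theory. G\'erard and Lenzmann \cite{GL} developed its Lax structure in the Hardy space and analyzed its multisolitons. For mass below $2\pi$, global well-posedness in the scaling-critical Hardy space was proved by Badreddine \cite{Bad} on the circle and by Killip, Laurens, and Vi\c{s}an \cite{KLV} on the line. Above this threshold, smooth solutions can blow up \cite{CL,KKK}.

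The passage from \eqref{CM} to \eqref{CCM}, however, has remained formal. Its subtlety is pointed out in \cite{KLV}, where the explicit solution formulas of the two systems are compared. We know of two rigorous results in this direction. Wright \cite{Wright} showed that long waves of small amplitude on the infinite chain are approximated by the Benjamin--Ono equation, as predicted in \cite{IP}. Wang \cite{Wang} showed that a fixed finite number of particles can be approximated by multisolitons whose density collapses onto them. Neither result addresses the regime of \cite{ABW}, in which many particles form a fluid whose density and velocity vary by order one. This is the regime that we treat.

Fix smooth $2\pi$-periodic functions $r>0$ and $u$, with $u$ real and $r$ of mean one. For each integer $N$, we consider the solution of \eqref{CM} with $x_{j+N}=x_j+2\pi$ for all $j\in\Z$ and
\begin{equation}\label{particle data}
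\int_{x_j(0)}^{x_{j+1}(0)}Nr(x)\,dx=2\pi,\qquad \dot x_j(0)=Nu\bigl(x_j(0)\bigr).
\end{equation}
The position $x_0(0)$ is arbitrary. By \eqref{dictionary}, the corresponding field is
\begin{equation}\label{field data}
q^0(x)=\sqrt{Nr(x)}\,\exp\Bigl(\tfrac{iN}{2}\int_0^x(u+r)\,dx'\Bigr).
\end{equation}
A Galilean boost $q\mapsto e^{i\kappa x-i\kappa^2t}q(t,x-2\kappa t)$ with $0\leq\kappa<1$ makes $q^0$ periodic, so there is a unique maximal smooth solution $q(t)$ of \eqref{CCM} with this initial data. We write $y_j(t)$ for the flow line of $q$ that starts at $x_j(0)$.

To leading order, both evolutions are formally described by the Euler equations
\[
\partial_\tau r+(ru)'=0,\qquad \partial_\tau u+uu'+rr'=0,\qquad\text{where }\tau=Nt.
\]
The speed of sound is $r$, and each of $v_\pm:=u\pm r$ solves the inviscid Burgers equation. Unless the data are constant, this description ends at the finite time $\tau=T_{\rm sh}$ at which two characteristics of the same family first meet. One then expects a dispersive shock (cf.\ \cite{ENS}), filled with oscillations whose wavelength is comparable to the distance between particles. The formal derivation presupposes that the fields vary slowly on this scale, so it gives no reason to trust \eqref{CCM} from then on.

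We will see that \eqref{CCM} nevertheless remains valid. The relevant time is that at which a slow characteristic catches up with a fast one that started ahead of it.

\begin{definition}\label{D:T*}
With $v_\pm=u\pm r$ evaluated at the initial time and $\inf\emptyset=\infty$, let
\[
T_*:=\inf\bigl\{\tau>0:\ x+\tau v_-(x)\geq x'+\tau v_+(x')\text{ for some }x\leq x'\bigr\}.
\]
\end{definition}

For $\tau\leq T_{\rm sh}$, the map $x\mapsto x+\tau v_+(x)$ is nondecreasing, so the inequality here fails by at least $2\tau\min r$. Consequently $T_*>T_{\rm sh}$ for all nonconstant data.

\begin{theorem}[Continuum limit]\label{T:main}
Let $0<\tau_0<T_*$ and $K>0$. If $N$ is sufficiently large, depending on $r,u,\tau_0,K$, then $q(t)$ exists and has no zeros for $0\leq t\leq\tau_0/N$. Throughout this interval,
\begin{equation}\label{main est}
\sup_{j\in\Z}\,\Bigl(|x_j(t)-y_j(t)|+|\dot x_j(t)-\dot y_j(t)|\Bigr)\leq N^{-K}.
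\end{equation}
\end{theorem}

The typical distance between particles is $1/N$. Thus \eqref{CCM} predicts the position of every individual particle, both before and after the shock forms.

We call the data \emph{subsonic} if $|u-u_*|<r$ everywhere, for some constant $u_*$. For example, any gas that starts from rest is subsonic, however uneven its density. In this case $T_*=\infty$, and we can go far beyond the Euler time scale.

\begin{theorem}[Subsonic data]\label{T:subsonic}
Suppose the data are subsonic and let $K>0$. For $N$ sufficiently large, the conclusions of Theorem~\ref{T:main} hold for $0\leq t\leq N^K$. If $r$ and $u$ are also real-analytic, then there exists $\sigma>0$ so that for $N$ sufficiently large they hold for $0\leq t\leq e^{\sigma N}$, with $e^{-\sigma N}$ on the right-hand side of \eqref{main est}.
\end{theorem}

The existence of $q(t)$ is a substantial part of these assertions, because its mass per period is $2\pi N$, which is $N$ times the threshold for global well-posedness. Along the way, we will show that a smooth periodic solution can only blow up if $\inf|q|$ approaches zero; see Corollary~\ref{C:vacuum}. We do not determine whether \eqref{main est} fails after time $T_*$, nor do we treat densities that vanish.

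Both theorems rest on an exact comparison of the two equations of motion. We write $C_-=1-C_+$.

\begin{theorem}[The equation of the flow lines]\label{T:flow}
Let $q$ be a smooth $2\pi$-periodic solution of \eqref{CCM} that has no zeros and has mass $2\pi N$ per period. Let $(y_j)_{j\in\Z}$ be flow lines with $\int_{y_j}^{y_{j+1}}\rho\,dx=2\pi$, and set $\Theta=\exp\bigl(i\int_{y_0(t)}^x\rho\,dx'\bigr)$. Then
\begin{equation}\label{flow eq}
\ddot y_j=\sum_{k\neq j}\frac{8}{(y_j-y_k)^3}+8\Re\bigl[C_-\log(1-\Theta)\bigr]'''(y_j).
\end{equation}
\end{theorem}

The last term vanishes when $\Theta$ is a Blaschke product. On the line, this is what happens for the multisolitons of \cite{GL}, whose definition is recalled in Section~\ref{S:7}. As a result, the approximation in \cite{Wang} has an exact counterpart.

\begin{theorem}[Multisolitons]\label{T:soliton}
Let $q$ be an $N$-soliton solution of \eqref{CCM} on the line and let $0<\alpha<2\pi$. The points $y_1(t)<\dots<y_N(t)$ defined by
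\[
\int_{-\infty}^{y_j(t)}|q(t,x)|^2\,dx=\alpha+2\pi(j-1)
\]
solve \eqref{CM}. After a Galilean change of frame, every $N$-particle solution of \eqref{CM} arises in this way.
\end{theorem}

\subsection*{Overview of the proofs}
A continuum limit is usually justified by a Taylor expansion followed by Gronwall's inequality. This is not available once a shock has formed. Instead, we show that the last term in \eqref{flow eq} remains negligible because $\Theta$ remains close to an inner function. At time zero this is clear, since $\Theta$ oscillates with the positive local frequency $Nr$. The problem is to propagate this information, with only polynomial losses, without knowing what the solution looks like.

Section~\ref{S:2} sets up the Lax pair and shows that the reflection of $\ol\Theta q$ is a second solution of \eqref{CCM}. Initially, $q$ and $\ol\Theta q$ have local frequencies $Nv_+/2$ and $Nv_-/2$. In Section~\ref{S:4} we probe both with a wave whose frequency lies in between. The Lax flow of either solution transports this wave almost as the free Schr\"odinger flow does. Comparing the two flows yields the desired property of $\Theta$. Such a probe can be kept free of caustics until time $T_*$.

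This argument requires polynomial bounds on $q$, which the conservation laws alone do not supply at large mass. In Section~\ref{S:3} we derive them from a \emph{lower} bound on $|q|$. The near analyticity of $\Theta$ returns such a lower bound, and so we can close a bootstrap.

In Section~\ref{S:5} we prove Theorem~\ref{T:flow} and show that \eqref{CM} is no more sensitive to external forces than a system of free particles. Section~\ref{S:6} combines these ingredients, and Section~\ref{S:7} treats multisolitons.

Several ideas come from earlier work. The relation between the Lax flow and the shift underlies the explicit formulas of \cite{Gerard,Bad,KLV}. Lemma~\ref{L:probe} descends from the observation in \cite[\S4]{KLV} that this flow fixes constants. Lemma~\ref{L:Liouville} is in the spirit of Brezis and Merle \cite{BM}. Theorem~\ref{T:flow} was suggested by the description of the particles as poles \cite{Krichever,ABW} and by Clark's description of level sets of inner functions as spectra \cite{Clark}.

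\subsection{Notation}
On $\T=\R/2\pi\Z$ we use $\langle f,g\rangle=\frac1{2\pi}\int_\T\ol fg\,dx$, the associated norm $\|\cdot\|$, and $\wh f(n)=\langle e^{inx},f\rangle$. We write $D=-i\partial$ and $H=-i\sgn(D)$. Functions are identified with multiplication operators; thus $qC_+\ol q$ is the map $f\mapsto qC_+(\ol qf)$.

Many estimates involve two parameters, $A\geq2$ and $0\leq\eps\leq1$. A quantity is \emph{tame} if it is bounded by $A^C$, and \emph{small} if it is bounded by $A^C\eps^c$. Here $C$ and $c$ are positive absolute constants that may change from line to line. By Cauchy--Schwarz,
\begin{equation}\label{interp}
\|f\|_{H^2}^2\lesssim\|f\|_{H^5}\,\sup_n|\wh f(n)|.
\end{equation}
Hence a function that is tame in $H^5$ and has uniformly small Fourier coefficients is small in $H^2$.

\section{The Lax pair}\label{S:2}

We use the local theory of Chapouto, Forlano, and Laurens \cite[Theorem~1.1]{CFL}: for $s\geq1$ and any $q^0\in H^s(\T)$, \eqref{CCM} has a unique solution in $C([-T,T];H^s)$, where $T>0$ depends only on $\|q^0\|_{H^s}$. There is no Hardy-space condition. Until Section~\ref{S:7}, a \emph{solution} is a $C_tH^{13}(\T)$ solution with $q^0\in C^\infty(\T)$. It can be continued as long as its $H^{13}$ norm stays bounded.

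Our Lax pair is that of \cite{KLV}, but acting on all of $L^2(\T)$, as in \cite{CFL}:
\[
\cL_q=D-qC_+\ol q \qtq{and} \cP_q=i\partial^2+2q\partial C_+\ol q .
\]
For bounded $q$, the operator $\cL_q$ is self-adjoint on $H^1(\T)$. We write $S$ for multiplication by $e^{ix}$.

\begin{proposition}\label{P:Lax}
Let $q$ be a solution. The equation $\partial_t\psi=\cP_{q(t)}\psi$ has a unitary propagator $U(t)$ with $U(0)=1$. It satisfies
\begin{gather}
q(t)=U(t)q^0,\qquad \cL_{q(t)}U(t)=U(t)\cL_{q^0},\label{conj}\\
S^*U(t)=U(t)G,\qtq{where}G=e^{-it(2\cL_{q^0}+1)}S^*.\label{shift}
\end{gather}
\end{proposition}

\begin{proof}
The operator $\cP_q$ is antisymmetric, and $[\partial^k,\cP_q]$ maps $H^k$ to $L^2$ for $k\leq10$. Galerkin approximation and the energy method therefore give a unitary propagator that preserves these spaces. Uniqueness follows by duality; compare \cite[\S2]{KLV}. As \eqref{CCM} reads $\partial_tq=\cP_qq$, we have $q(t)=U(t)q^0$.

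The second identity in \eqref{conj} follows from $\partial_t\cL_q=[\cP_q,\cL_q]$. To check this, we compute
\begin{align*}
[i\partial^2,qC_+\ol q]&=iq''C_+\ol q-iqC_+\ol q''+2i\bigl(q'\partial C_+\ol q+q\partial C_+\ol q'\bigr),\\
[2q\partial C_+\ol q,D]&=2i\bigl(q'\partial C_+\ol q+q\partial C_+\ol q'\bigr),\\
[2q\partial C_+\ol q,qC_+\ol q]&=2qC_+\rho'C_+\ol q.
\end{align*}
Let $g$ be the function $C_+\rho'$. Then $\rho'=g+\ol g$ and, as operators, $C_+\rho'C_+=gC_++C_+\ol g$. Thus
\[
[\cP_q,\cL_q]=-(iq''+2qg)C_+\ol q-qC_+\ol{(iq''+2qg)}=\partial_t\cL_q .
\]

Lastly, $S^*\partial C_+S=\partial C_++iC_+$, whence $S^*\cP_qS=\cP_q-i(2\cL_q+1)$. By \eqref{conj}, the operator $Y=U^*S^*US$ then solves $\partial_tY=-i(2\cL_{q^0}+1)Y$ with $Y(0)=1$. This gives \eqref{shift}.
\end{proof}

\begin{lemma}\label{L:Sobolev}
If $k\geq1$ and $\|q\|_{H^k}\leq A$, then for $0\leq j\leq k+1$ the domain of $\cL_q^j$ is $H^j$, and
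\begin{equation}\label{norms}
A^{-C_k}\|f\|_{H^j}\leq\sum_{l=0}^j\|\cL_q^lf\|\leq A^{C_k}\|f\|_{H^j}.
\end{equation}
Solutions are smooth. If $\|q^0\|_{H^{13}}$ and $\|q(t)\|_{L^\infty}$ are tame, then so is $\|q(t)\|_{H^{13}}$.
\end{lemma}

\begin{proof}
For $0\leq j\leq k$, the operator $qC_+\ol q$ is bounded on $H^j$ with norm $O_k(A^2)$. The first assertion follows from $D=\cL_q+qC_+\ol q$ by induction on $j$.

By \eqref{conj}, every norm $\|\cL_q^lq\|$ is finite and conserved. Moreover,
\[
\|Dq\|\leq\|\cL_qq\|+\|q\|_{L^\infty}^2\|q\|.
\]
Starting from this, we apply \eqref{norms} with $f=q(t)$ and $k=1,2,\ldots$ to bound each Sobolev norm in turn.
\end{proof}

Suppose now that $\|q^0\|^2=N$ is an integer. The density obeys $\partial_t\rho+J'=0$ with $J=2\Im(\ol qq')-\rho^2$, and $J=\rho V$ wherever $q\neq0$. We may therefore define $\Phi(t,x)$ by
\begin{equation}\label{Phi}
\Phi'=\rho \qtq{and} \partial_t\Phi=-J .
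\end{equation}
The function $\Theta:=e^{i\Phi}$ is periodic. The additive constant in $\Phi$ will not affect any estimate, and one choice of it gives the function in Theorem~\ref{T:flow}. We write $\Theta_0=\Theta(0)$ and $[Rf](x)=f(-x)$.

\begin{lemma}[The mirror solution]\label{L:mirror}
The function $\wt q:=R(\ol\Theta q)$ is a solution. Its propagator is $\wt U(t)=R\,\ol{\Theta(t)}\,U(t)\,\Theta_0R$.
\end{lemma}

\begin{proof}
Set $p=\ol\Theta q$. Then $2p\ol p'=\rho'-2i\Im(\ol qq')+2i\rho^2$, and so
\begin{align*}
\ol\Theta\cP_q\Theta&=i(\partial+i\rho)^2+2p\partial\,\ol p-2p\partial C_-\ol p\\
&=i\partial^2-2p\partial C_-\ol p+\bigl(2p\ol p'-\rho'-i\rho^2\bigr)
=i\partial^2-2p\partial C_-\ol p+i\partial_t\Phi .
\end{align*}
As $R\partial C_-R=-\partial C_+$, it follows that $R\ol\Theta(\partial_t-\cP_q)\Theta R=\partial_t-\cP_{\wt q}$. This proves both claims.
\end{proof}

\section{A priori bounds away from vacuum}\label{S:3}

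The conserved norms $\|q\|$ and $\|\cL_qq\|$ do not prevent a soliton from concentrating. We now show that they do so, with polynomial bounds, if $q$ stays away from zero. The reason is that $\log\rho$ nearly solves a Liouville equation, for which a tall peak must be accompanied by a deep trough.

\begin{lemma}\label{L:Liouville}
Let $q\in C^\infty(\T)$ satisfy $\|q\|+\|\cL_qq\|\leq A$ and $|q|\geq A^{-1}$. Then $\|q\|_{L^\infty}$ is tame.
\end{lemma}

\begin{proof}
Let $f=\log\rho$. Taking imaginary parts in $\cL_qq/q=Dq/q-C_+\rho$ gives $f'+H\rho=-2\Im(\cL_qq/q)$. Applying $H$, we obtain
\begin{equation}\label{Liouville}
|D|f=\rho+g\qtq{with}\|g\|\leq3A^2.
\end{equation}
After a translation, $\rho$ attains its maximum $B$ at $x=0$. For $y>0$, put
\[
F(y)=\bigl[e^{-y|D|}f\bigr](0) \qtq{and} \mu(y)=y\bigl[e^{-y|D|}\rho\bigr](0).
\]
Then $F\geq-2\log A$ and $0\leq\mu(y)\leq By$. Set $\ell=A^{-4}$. For $0<y\leq\ell$, \eqref{Liouville} and Cauchy--Schwarz give $|yF'(y)+\mu(y)|\lesssim(y/\ell)^{1/2}$. Hence
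\begin{equation}\label{F}
F(y)=\log B-\int_0^y\mu(s)\,\frac{ds}s+O(1).
\end{equation}
The operator $\partial_y(ye^{-y|D|})$ is convolution on $\R$ with the probability density $\frac2\pi yx^2(x^2+y^2)^{-2}$. Jensen's inequality therefore yields
\begin{equation}\label{Jensen}
\mu'\geq\exp\bigl((yF)'\bigr)\gtrsim e^{F-\mu}\qtq{for}0<y\leq\ell.
\end{equation}
In particular, $\mu$ is increasing on this interval.

Let $\eta\in(0,1)$ be an absolute constant to be chosen, and set $y_1=2^{1/\eta}/B$. If $y_1>\ell$, then $B$ is tame and we are done. Otherwise, we claim that $\mu(y_1)>1+\eta$. If not, then \eqref{F} and $\mu(s)\leq\min(Bs,1+\eta)$ give
\[
F(y)\geq\log B-(1+\eta)\log(By)-O(1)\qtq{for}B^{-1}\leq y\leq y_1.
\]
By \eqref{Jensen}, $\mu'(y)\geq c_0B(By)^{-1-\eta}$ on this interval, with $c_0>0$ independent of $\eta$. Integrating gives $\mu(y_1)\geq c_0/(2\eta)$, which is a contradiction once we fix $\eta<c_0/4$.

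Thus $\mu>1+\eta$ on $[y_1,\ell]$. Returning to \eqref{F}, we find
\[
-2\log A\leq F(\ell)\leq\log B-(1+\eta)\log(B\ell)+O(1).
\]
This says that $B^\eta\lesssim A^2\ell^{-1-\eta}$, so $B$ is tame.
\end{proof}

Combining this with \eqref{conj} and Lemma~\ref{L:Sobolev}, we obtain the following.

\begin{corollary}\label{C:vacuum}
Let $q$ be a solution with $\|q^0\|_{H^{13}}\leq A$. Then $\|q(t)\|_{H^{13}}$ is tame at every time at which $\min|q(t)|\geq A^{-1}$. In particular, if the solution blows up at a finite time $T$, then $\min|q(t)|\to0$ as $t\to T$.
\end{corollary}

\section{Persistence of analyticity}\label{S:4}

In this section, we fix a solution with $\|q^0\|^2=N$ an integer, a time $t\geq0$ in its interval of existence, and a function $\phi\in C^\infty(\T)$ with $|\phi|\equiv1$. This is the probe mentioned in the introduction. For $n\geq0$, set
\[
f_n=e^{-it\Delta}\bigl(e^{-inx}\phi\bigr).
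\]
By \eqref{shift} with $q\equiv0$,
\begin{equation}\label{fn}
f_{n+1}=e^{-it(2D+1)}S^*f_n,\qtq{and so}f_n(x)=c_ne^{-inx}f_0(x-2nt)
\end{equation}
with $|c_n|=1$. We measure the interaction between the probe and the initial data by
\begin{align}
\delta_t(q^0,\phi)&:=\sum_{n\geq0}\ \sup_{0\leq y\leq2t}\bigl\|C_+\bigl[\ol{q^0}\,f_n(\cdot+y)\bigr]\bigr\|,\label{delta}\\
\mathcal E_t(q^0,\phi)&:=\delta_t(q^0,\phi)+\delta_t(\wt q^{\,0},R\phi)+\sup_{n\geq0}|\langle f_n,\Theta_0f_0\rangle|.\label{E}
\end{align}
These quantities involve only $q^0$ and the free flow. For example, $\delta_t(q^0,e^{-ix})=0$ if $q^0$ belongs to the Hardy space.

\begin{lemma}\label{L:probe}
Suppose that $t$ and the $H^{13}$ norms of $q^0$, $q(t)$, and $\phi$ are tame, and that $\delta_t(q^0,\phi)\leq\eps$. Then there is a constant $a$ with $|a|=1$ so that
\[
\sup_{n\geq0}\ \bigl\|U(t)f_n-ae^{-inx}\phi\bigr\|\quad\text{is small.}
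\]
\end{lemma}

\begin{proof}
Write $U=U(t)$. By \eqref{fn} and Duhamel's formula,
\[
Gf_{n-1}-f_n=\bigl(e^{-2it\cL_{q^0}}e^{2itD}-1\bigr)f_n
=2i\int_0^te^{-2is\cL_{q^0}}q^0C_+\bigl[\ol{q^0}f_n(\cdot+2s)\bigr]\,ds.
\]
As $G$ is unitary, telescoping gives $\|G^nf_0-f_n\|\leq2t\|q^0\|_{L^\infty}\eps$ for all $n\geq0$. Setting $\psi=Uf_0$ and using \eqref{shift}, we deduce that
\begin{equation}\label{shifted psi}
\sup_{n\geq0}\ \bigl\|e^{-inx}\psi-Uf_n\bigr\|\quad\text{is small.}
\end{equation}
It remains to show that $\chi:=\psi\ol\phi$ is close in $L^2$ to a unimodular constant.

By \eqref{conj} and \eqref{norms}, $\psi$ and $\chi$ are tame in $H^{13}$. Thus \eqref{interp} applies to all the products below. From \eqref{shifted psi} we see that for any $g$ that is tame in $L^2$,
\begin{equation}\label{coeff}
\bigl(\ol{Ug}\,\psi\bigr)\wh{\ }(n)=\langle Ug,e^{-inx}\psi\rangle=\langle g,f_n\rangle+\text{small},\quad\text{uniformly for $n\geq0$.}
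\end{equation}
We use this with three choices of $g$.

First, take $g=q^0$. Then $Ug=q(t)$ and $|\langle g,f_n\rangle|\leq\eps$. Hence $C_+(\ol{q(t)}\psi)$ is small in $H^2$.

Next, take $g=f_0$. Then $\langle g,f_n\rangle=\langle\phi,e^{-inx}\phi\rangle=\langle1,e^{-inx}\rangle$, so the Fourier coefficients of $|\chi|^2-1$ with $n\geq0$ are small. As this function is real, it is small in $H^2$.

Lastly, take $g=\cL_{q^0}f_0$. In $L^2$, this differs from $Df_0$ by a small amount. By the first step, $Ug=\cL_{q(t)}\psi$ likewise differs from $D\psi$ by a small amount. Since $\langle Df_0,f_n\rangle=\langle D\phi,e^{-inx}\phi\rangle$, \eqref{coeff} shows that
\[
\ol{D\psi}\,\psi-\ol{D\phi}\,\phi=i\ol\chi'\chi+\bigl(|\chi|^2-1\bigr)\ol{D\phi}\,\phi
\]
has small Fourier coefficients for $n\geq0$. By the second step, so does $\ol\chi'\chi$. Its real part $\frac12(|\chi|^2)'$ is small in $L^2$, so its coefficients with $n<0$ are small too. Thus $\ol\chi'\chi$ is small in $L^2$, and hence so is
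\[
\chi'=\chi\,\ol{(\ol\chi'\chi)}-\bigl(|\chi|^2-1\bigr)\chi'.
\]
As $\|\chi\|=1$, the Poincar\'e inequality completes the proof.
\end{proof}

Applying this lemma to both $q$ and its mirror image gives the main result of the section.

\begin{proposition}\label{P:analytic}
Suppose that $t$ and the $H^{13}$ norms of $q^0$, $q(t)$, and $\phi$ are tame, and that $\mathcal E_t(q^0,\phi)\leq\eps$. Then $\|C_-\Theta(t)\|_{L^\infty}$ is small. Moreover, $|q(t)|^2$ is bounded below by $1$ minus a small quantity.
\end{proposition}

\begin{proof}
As $\Theta'=i\rho\Theta$, the functions $\Theta$ and $\wt q$ are tame in $H^{13}$ at times $0$ and $t$. We may therefore apply Lemma~\ref{L:probe} to $\wt q$ and $R\phi$. By Lemma~\ref{L:mirror}, the case $n=0$ says that $U(t)(\Theta_0f_0)$ differs from $\wt a\,\Theta(t)\phi$ by a small amount in $L^2$, where $|\wt a|=1$. Combining this with Lemma~\ref{L:probe} for $q$ and the unitarity of $U(t)$, we find that
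\[
\bigl|\wh{\Theta(t)}(-n)\bigr|=\bigl|\langle e^{-inx}\phi,\Theta(t)\phi\rangle\bigr|=|\langle f_n,\Theta_0f_0\rangle|+\text{small}
\]
is small, uniformly for $n\geq0$. By \eqref{interp}, both $C_-\Theta(t)$ and $C_-g$ are small in $H^2$, where $g:=e^{-ix}\Theta(t)$.

As $|g|\equiv1$ and the Poisson kernel is a probability density, $\Re(\ol g\,e^{-y|D|}g)\leq1$ pointwise, with equality at $y=0$. Differentiating in $y$ gives $\Re(\ol g\,|D|g)\geq0$. Since $D=|D|+2DC_-$, we conclude that
\[
\rho-1=\ol gDg\geq-2\|DC_-g\|_{L^\infty}.\qedhere
\]
\end{proof}

\section{Flow lines}\label{S:5}

We first derive \eqref{flow eq}. We then estimate its last term and the effect of that term on the particles.

\begin{proof}[Proof of Theorem~\ref{T:flow}]
Write $q=\sqrt\rho\,e^{i\theta}$ locally, so that $V=2\theta'-\rho$. As $2i\partial C_+=i\partial-|D|$, the equation \eqref{CCM} amounts to $\partial_t\rho+(\rho V)'=0$ together with
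\[
\partial_t\theta=-(\theta')^2+\tfrac{(\sqrt\rho)''}{\sqrt\rho}+|D|\rho .
\]
Consequently,
\begin{equation}\label{Euler}
\partial_tV+VV'=\Bigl(2\tfrac{(\sqrt\rho)''}{\sqrt\rho}-\tfrac12\rho^2+2|D|\rho\Bigr)'.
\end{equation}
The left-hand side is the acceleration of a flow line.

Normalize $\Phi$ so that $\Phi(t,y_j(t))=2\pi j$. Near $y_j$, consider the smooth function
\[
h_j(x)=\log\Bigl|\frac{\sin(\Phi(x)/2)}{x-y_j}\Bigr|.
\]
With $s=x-y_j$, and with $\rho$ and its derivatives evaluated at $y_j$,
\[
h_j=\log\tfrac\rho2+\log\Bigl(1+\tfrac{\rho'}{2\rho}s+\tfrac{\rho''}{6\rho}s^2+\tfrac{\rho'''}{24\rho}s^3\Bigr)-\tfrac{\rho^2s^2+\rho\rho's^3}{24}+O(s^4).
\]
Reading off the coefficient of $s^3$, we get
\[
4h_j'''(y_j)=\tfrac{\rho'''}\rho-\tfrac{2\rho'\rho''}{\rho^2}+\tfrac{(\rho')^3}{\rho^3}-\rho\rho'
=\Bigl(2\tfrac{(\sqrt\rho)''}{\sqrt\rho}-\tfrac12\rho^2\Bigr)'(y_j).
\]
Thus \eqref{Euler} becomes
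\begin{equation}\label{local}
\ddot y_j=4h_j'''(y_j)+2\bigl(|D|\rho\bigr)'(y_j).
\end{equation}

Using principal branches, we now define
\[
Z=\log(1-\Theta)-\sum_{k=1}^N\log\bigl(1-e^{i(x-y_k)}\bigr).
\]
The singularities cancel, so $Z$ is smooth and periodic, and $\Im Z'=\frac12(\rho-N)$. The sum contains only positive frequencies, so $C_-Z=C_-\log(1-\Theta)$. Since $2\Re C_-Z$ and $\Re Z+H\Im Z$ differ by a constant,
\[
8\Re\bigl[C_-\log(1-\Theta)\bigr]'''=4\Re Z'''+2\bigl(|D|\rho\bigr)'.
\]
On the other hand, $(\log|\sin\frac x2|)'''=2\sum_{n\in\Z}(x-2\pi n)^{-3}$ and $y_{k+N}=y_k+2\pi$. Therefore
\[
h_j'''(y_j)=\Re Z'''(y_j)+\sum_{k\neq j}\frac2{(y_j-y_k)^3}.
\]
Substituting the last two identities into \eqref{local} gives \eqref{flow eq}.
\end{proof}

\begin{lemma}\label{L:force}
Suppose that at some time $\rho\geq\frac12$, $\|q\|_{H^{13}}$ is tame, and $\|C_-\Theta\|_{L^\infty}$ is small. Then $[C_-\log(1-\Theta)]'''$ is small in $L^\infty$.
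\end{lemma}

\begin{proof}
As $\log(1-\Theta)=-\sum_{n\geq1}\Theta^n/n$ in $L^2$, it suffices to show that
\begin{equation}\label{double sum}
\sum_{m,n\geq1}\frac{m^3}n\bigl|\wh{\Theta^n}(-m)\bigr|
\end{equation}
is small. We estimate the coefficients in two ways. First,
\[
C_-\Theta^n=C_-\bigl[(C_-\Theta)(C_+\Theta^{n-1})\bigr]+C_-\bigl[\Theta\,C_-\Theta^{n-1}\bigr],
\]
and so by induction $\|C_-\Theta^n\|\leq n\|C_-\Theta\|_{L^\infty}$. Secondly, the phase $n\Phi+mx$ has derivative $(n+m)\omega$, where $\omega=\frac{n\rho+m}{n+m}$ is at least $\frac12$ and is tame in $C^{12}$. Twelve integrations by parts give $|\wh{\Theta^n}(-m)|\leq A^C(n+m)^{-12}$.

The geometric mean of these two bounds is $A^C\eps^cn^{1/2}(n+m)^{-6}$. With this, \eqref{double sum} converges and is small.
\end{proof}

For configurations with $x_{j+N}=x_j+2\pi$, the system \eqref{CM} takes Sutherland's form
\[
\ddot x_j=\sum_{1\leq k\leq N,\ k\neq j}\frac{\cos((x_j-x_k)/2)}{\sin^3((x_j-x_k)/2)},\qquad1\leq j\leq N.
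\]
By conservation of energy, its solutions are global and free of collisions. We recall their classical description \cite{KKS,OP}. If the initial positions and velocities are $x_j$ and $p_j$, then the numbers $e^{ix_j(t)}$ are the eigenvalues of the unitary matrix
\begin{equation}\label{OP}
\diag(e^{ix_j})\,e^{it\Lambda},\qtq{where}\Lambda_{jj}=p_j\qtq{and}\Lambda_{jk}=\frac i{\sin((x_j-x_k)/2)}\quad(j\neq k).
\end{equation}
This has the following consequence, in which neither $N$ nor the energy appears.

\begin{lemma}\label{L:stable}
Let $y(t)$ be a collision-free motion with $y_{j+N}=y_j+2\pi$ that solves \eqref{CM} with continuous forces $g_j(t)$ added to the right-hand side. Let $x(t)$ be the solution of \eqref{CM} with the same initial positions and velocities. Then
\[
|x_j(t)-y_j(t)|\leq\int_0^t(t-s)\max_k|g_k(s)|\,ds\qtq{for}t\geq0.
\]
\end{lemma}

\begin{proof}
Let $X_j(t;x,p)$ denote the $j$th position at time $t$ of the solution of \eqref{CM} with data $(x,p)$. Differentiating \eqref{OP} with respect to $p$ in the direction $g\in\R^N$ produces a matrix of norm at most $t\max_k|g_k|$. The eigenvalues are simple and the matrix \eqref{OP} is unitary, so first-order perturbation theory gives
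\[
|g\cdot\nabla_pX_j(t;x,p)|\leq t\max_k|g_k|.
\]
The function $s\mapsto X_j(t-s;y(s),\dot y(s))$ equals $x_j(t)$ at $s=0$ and $y_j(t)$ at $s=t$. Its derivative is $g(s)\cdot\nabla_pX_j(t-s;y(s),\dot y(s))$. Integrating proves the claim.
\end{proof}

\section{The continuum limit}\label{S:6}

We begin with a statement that is not asymptotic and does not require slowly varying data.

\begin{theorem}\label{T:quant}
There are absolute constants $C_0,c_0>0$ with the following property. Let $A\geq2$ and $0<T\leq A$. Let $q^0\in C^\infty(\T)$ be such that $\|q^0\|^2=N$ is an integer, $|q^0|\geq1$, and $\|q^0\|_{H^{13}}\leq A$. Suppose that for each $t\in[0,T]$ there is a smooth unimodular function $\phi_t$ on $\T$ with
\[
\|\phi_t\|_{H^{13}}\leq A\qtq{and}\mathcal E_t(q^0,\phi_t)\leq\eps,\qtq{where}A^{C_0}\eps^{c_0}\leq1.
\]
Then the solution $q$ exists on $[0,T]$ and satisfies $|q|^2\geq\frac12$. Moreover, if $(y_j)$ are flow lines as in Theorem~\ref{T:flow} and $(x_j)$ solves \eqref{CM} with the same initial positions and velocities, then
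\[
|x_j(t)-y_j(t)|+|\dot x_j(t)-\dot y_j(t)|\leq A^{C_0}\eps^{c_0}\qtq{for all}j\in\Z,\ t\in[0,T].
\]
\end{theorem}

\begin{proof}
By taking $C_0$ large and $c_0$ small, we can make each of the finitely many small quantities below less than any prescribed power of $1/A$.

Let $T_1\leq T$ be maximal such that the solution exists and satisfies $\rho\geq\frac12$ on $[0,T_1)$. By Corollary~\ref{C:vacuum}, $\|q(t)\|_{H^{13}}$ is tame on this interval, so the solution extends beyond $T_1$. Proposition~\ref{P:analytic} then improves the lower bound to $\rho\geq\frac34$ on $[0,T_1]$. By continuity, $T_1=T$.

Proposition~\ref{P:analytic} and Lemma~\ref{L:force} now show that the last term in \eqref{flow eq} is small on $[0,T]$. By Lemma~\ref{L:stable}, $\sup_j|x_j-y_j|$ is small. Next,
\[
y_{j+1}-y_j\geq2\pi/\max\rho\geq A^{-C}.
\]
By the mean value theorem, the right-hand sides of \eqref{CM} evaluated at $x$ and at $y$ therefore differ by a small amount. Thus $\ddot x_j-\ddot y_j$ is small, and integrating in time gives the bound on the velocities.
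\end{proof}

It remains to find probes for the data \eqref{field data}. This is where the time $T_*$ enters.

\begin{lemma}\label{L:w}
If $0<\tau_0<T_*$, then there are a smooth periodic function $w$ and a number $\gamma\in(0,1)$ so that $v_-<w<v_+$ and $1+\tau_0w'\geq\gamma$.
\end{lemma}

\begin{proof}
Fix $\tau_1\in(\tau_0,T_*)$ and let $g(x)=\max_{x'\leq x}[x'+\tau_1v_-(x')]$. This function is continuous and nondecreasing, and $g(x)-x$ is periodic. By Definition~\ref{D:T*},
\[
x+\tau_1v_-(x)\leq g(x)<x+\tau_1v_+(x).
\]
After adding a small positive constant and mollifying, we may assume that $g$ is smooth and that both inequalities are strict. We take $w=(g-x)/\tau_1$ and $\gamma=1-\tau_0/\tau_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Implicit constants may depend on $r$, $u$, $\tau_0$, and the order of differentiation, but not on $N$ or $t\in[0,\tau_0/N]$. By Galilean invariance, we may add a constant of size $O(1/N)$ to $u$ so that $q^0=\sqrt{Nr}\,e^{i\theta}$ is periodic; here $\theta'=\frac N2v_+$. Similarly, we add a constant of size $O(1/N)$ to the function $w$ of Lemma~\ref{L:w} so that $\frac N2\int_\T w\,dx\in2\pi\Z$. For large $N$, the differences $v_+-w$ and $w-v_-$ remain bounded below, uniformly in $N$.

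Let $\vartheta$ be the solution of $\partial_t\vartheta+(\vartheta')^2=0$ with $\vartheta(0,x)=\frac N2\int_0^xw$. By the method of characteristics,
\[
\vartheta'\bigl(t,x+Ntw(x)\bigr)=\tfrac N2w(x).
\]
As $1+Ntw'\geq\gamma$ for $0\leq t\leq\tau_0/N$, this solution is smooth there, and $\vartheta'/N$ is periodic and bounded in every $C^k$. We choose $\phi_t=e^{i\vartheta(t)}$, which is periodic.

To describe $f_0=e^{-it\Delta}\phi_t$, write $e^{i(s-t)\Delta}\phi_t=b(s)e^{i\vartheta(s)}$ for $0\leq s\leq t$. Then
\[
\partial_sb+2\vartheta'b'+\vartheta''b=ib''\qtq{and}b(t)\equiv1.
\]
The standard energy estimate gives $\bigl|\frac d{ds}\|b\|_{H^k}^2\bigr|\lesssim N\|b\|_{H^k}^2$. Since $t\leq\tau_0/N$, we conclude that $f_0=b(0)e^{i\vartheta(0)}$ with $b(0)$ bounded in every $C^k$.

Now fix $m,n\geq0$ and $0\leq y\leq2t$. By \eqref{fn}, the $m$th Fourier coefficient of $\ol{q^0}f_n(\cdot+y)$ has the form $\sqrt N\int_\T\beta e^{i\Psi}\,dx$, where $\beta$ is bounded in every $C^k$ and
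\[
-\Psi'(x)=m+n+\tfrac N2v_+(x)-\tfrac N2w(x+y-2nt).
\]
As $w'\geq-(1-\gamma)/\tau_0$ and $Nt\leq\tau_0$, we have
\begin{equation}\label{one sided}
\tfrac N2\bigl[w(x-2nt)-w(x)\bigr]\leq(1-\gamma)n .
\end{equation}
The shift by $y$ changes $\Psi'$ by $O(1)$. Therefore
\[
-\Psi'\geq m+\gamma n+\tfrac N2(v_+-w)-O(1)\gtrsim m+n+N
\]
for large $N$. All higher derivatives of $\Psi$ are $O(N)$. Repeated integration by parts shows that the coefficient is $O_M\bigl((m+n+N)^{-M}\bigr)$ for every $M$. Summing in $m$ and $n$ gives $\delta_t(q^0,\phi_t)=O_M(N^{-M})$ for every $M$.

The same argument bounds $\delta_t(\wt q^{\,0},R\phi_t)$. Indeed, up to constant phases, $\wt q^{\,0}$ and $R\phi_t$ are obtained by replacing $(r,u,w)$ with $(Rr,-Ru,-Rw)$, and this preserves the conclusions of Lemma~\ref{L:w}.

Lastly, $\langle f_n,\Theta_0f_0\rangle$ is an integral of the same type. By \eqref{one sided}, its phase has derivative
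\[
n+Nr(x)+\tfrac N2\bigl[w(x)-w(x-2nt)\bigr]\geq\gamma n+Nr(x).
\]
Altogether, $\mathcal E_t(q^0,\phi_t)=O_M(N^{-M})$ for every $M$, uniformly in $t$.

By \eqref{particle data} and \eqref{field data}, consecutive flow lines $y_j$ enclose mass $2\pi$, and $\dot y_j(0)=\dot x_j(0)$. The theorem now follows from Theorem~\ref{T:quant} with $A=N^{14}$ and $M$ sufficiently large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:subsonic}]
We normalize $q^0$ as before, and use the same probe $\phi=e^{ik_0x}$ at all times, with $k_0=\lfloor Nu_*/2\rfloor$. Each $f_n(\cdot+y)$ is then a unimodular multiple of $e^{i(k_0-n)x}$. Thus $\mathcal E_t(q^0,\phi)$ does not depend on $t$. It is made up of integrals $\int_\T\beta e^{i\Psi}\,dx$ in which $\beta$ is $\sqrt{Nr}$, $\sqrt{NRr}$, or $1$, and in which, respectively,
\[
-\Psi'=m+n+\tfrac N2v_+-k_0,\quad -\Psi'=m+n+k_0-\tfrac N2Rv_-,\quad\text{or}\quad\Psi'=n+Nr.
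\]
In the last case we set $m=0$. As $v_-<u_*<v_+$, we always have $|\Psi'|\gtrsim m+n+N$. Integration by parts gives $\mathcal E_t=O_M(N^{-M})$ for every $M$. The first claim follows from Theorem~\ref{T:quant} with $T=N^K$ and $A=N^{K+14}$.

If $r$ and $u$ are analytic, then $\beta$ and $\Psi$ extend holomorphically to a fixed strip, where
\[
\Im\Psi(x+i\eta)=\eta\Psi'(x)+O(N\eta^2).
\]
We shift the contour by $i\eta$, with $\eta$ small, independent of $N$, and of the same sign as $\Psi'$. This bounds each integral by $e^{-c_1(m+n+N)}$ for some $c_1>0$ and all large $N$. Hence $\mathcal E_t\lesssim e^{-c_1N}$. The second claim follows from Theorem~\ref{T:quant} with $T=A=e^{\sigma N}$, for any $0<\sigma<c_0c_1/(C_0+1)$.
\end{proof}

\section{Multisolitons}\label{S:7}

We now work on the line. Following G\'erard and Lenzmann \cite{GL}, an \emph{$N$-soliton profile} is a rational function $q=P/Q$ with the following properties: $Q$ is a monic polynomial of degree $N$ whose zeros lie in the open lower half-plane, $\deg P<N$, and
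\begin{equation}\label{soliton}
|q|^2=-i\bigl(\log(\ol Q/Q)\bigr)'\quad\text{on $\R$.}
\end{equation}
They prove that the solution of \eqref{CCM} with such initial data is global and is an $N$-soliton profile at every time. By \eqref{soliton}, $\rho$ is $2\pi$ times a sum of $N$ Poisson kernels. In particular, $\rho>0$, $\int\rho\,dx=2\pi N$, and $|D|\rho=2(\log|Q|)''$.

\begin{proof}[Proof of Theorem~\ref{T:soliton}]
The function $\Phi=\int_{-\infty}^x\rho\,dx'-\alpha$ satisfies \eqref{Phi}, so the $y_j$ are flow lines. The derivation of \eqref{local} applies without change on the line. By \eqref{soliton},
\[
1-e^{i\Phi}=\frac{Q-e^{-i\alpha}\ol Q}{Q}=\frac{1-e^{-i\alpha}}{Q}\prod_{k=1}^N(x-y_k).
\]
Thus $h_j=\sum_{k\neq j}\log|x-y_k|-\log|Q|$, up to a constant. The terms involving $Q$ cancel in \eqref{local}, and what remains is \eqref{CM}.

For the converse, we use a rational-function identity that also appears in \cite{Wang}. Given positions $x_1<\dots<x_N$ and velocities $p_j$, consider the Hermitian matrix with diagonal entries $p_j$ and off-diagonal entries $2i/(x_j-x_k)$. After subtracting a common constant from the velocities, it has a nonzero null vector $\psi$. Define
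\[
F(x)=\sum_k\frac{\psi_k}{x-x_k},\qquad m(x)=\sum_k\frac{|\psi_k|^2}{x_k-x},\qquad F_j=\sum_{k\neq j}\frac{\psi_k}{x_j-x_k}.
\]
The equation for $\psi$ reads $F_j=\frac i2p_j\psi_j$. Hence $\Re(\ol\psi_jF_j)=0$, and partial fractions give $|F|^2=m'$ on $\R$. No $\psi_j$ can vanish, for otherwise $m'(x_j)=|F_j|^2=0$, which is impossible.

Now set $Q=(1-im)\prod_k(x-x_k)$ and $q^0=\sqrt2\,F/(m+i)$. As $m$ maps the upper half-plane into itself and has a pole at each $x_k$, the zeros of the monic polynomial $Q$ lie in the open lower half-plane. Moreover, $\ol Q/Q=\frac{1+im}{1-im}$ and $|q^0|^2=\frac{2m'}{1+m^2}$, so \eqref{soliton} holds and $q^0$ is an $N$-soliton profile. Since $\ol Q/Q=-1$ at each $x_j$, these are the points $y_j(0)$ for $\alpha=\pi$. Expanding $F$ and $m$ at $x_j$ gives
\[
2\Im\frac{(q^0)'}{q^0}(x_j)=2\Im\frac{F_j}{\psi_j}+\frac2{|\psi_j|^2}=p_j+|q^0(x_j)|^2 .
\]
Thus $\dot y_j(0)=V(0,x_j)=p_j$. Uniqueness for \eqref{CM} completes the proof.
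\end{proof}

\begin{thebibliography}{99}

\bibitem{ABW} A.~G. Abanov, E.~Bettelheim, and P.~Wiegmann, \emph{Integrable hydrodynamics of Calogero--Sutherland model: bidirectional Benjamin--Ono equation}, J. Phys. A \textbf{42} (2009), 135201.

\bibitem{Bad} R.~Badreddine, \emph{On the global well-posedness of the Calogero--Sutherland derivative nonlinear Schr\"odinger equation}, Pure Appl. Anal. \textbf{6} (2024), 379--414.

\bibitem{BM} H.~Brezis and F.~Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations \textbf{16} (1991), 1223--1253.

\bibitem{Calogero} F.~Calogero, \emph{Solution of the one-dimensional $N$-body problems with quadratic and/or inversely quadratic pair potentials}, J. Math. Phys. \textbf{12} (1971), 419--436.

\bibitem{CFL} A.~Chapouto, J.~Forlano, and T.~Laurens, \emph{Well-posedness for the periodic intermediate nonlinear Schr\"odinger equation}, arXiv:2605.30657.

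\bibitem{CL} X.~Chen and E.~Lenzmann, \emph{Finite-time blow-up for the Calogero--Sutherland derivative NLS on $\T$}, arXiv:2605.28789.

\bibitem{Clark} D.~N. Clark, \emph{One dimensional perturbations of restricted shifts}, J. Analyse Math. \textbf{25} (1972), 169--191.

\bibitem{ENS} G.~A. El, L.~T.~K. Nguyen, and N.~F. Smyth, \emph{Dispersive shock waves in systems with nonlocal dispersion of Benjamin--Ono type}, arXiv:1705.09996.

\bibitem{Gerard} P.~G\'erard, \emph{An explicit formula for the Benjamin--Ono equation}, Tunis. J. Math. \textbf{5} (2023), 593--603.

\bibitem{GL} P.~G\'erard and E.~Lenzmann, \emph{The Calogero--Moser derivative nonlinear Schr\"odinger equation}, Comm. Pure Appl. Math. \textbf{77} (2024), 4008--4062.

\bibitem{IP} B.~Ingimarson and R.~L. Pego, \emph{On long waves and solitons in particle lattices with forces of infinite range}, arXiv:2310.02271.

\bibitem{KKS} D.~Kazhdan, B.~Kostant, and S.~Sternberg, \emph{Hamiltonian group actions and dynamical systems of Calogero type}, Comm. Pure Appl. Math. \textbf{31} (1978), 481--507.

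\bibitem{KLV} R.~Killip, T.~Laurens, and M.~Vi\c{s}an, \emph{Scaling-critical well-posedness for continuum Calogero--Moser models on the line}, Commun. Amer. Math. Soc. \textbf{5} (2025); arXiv:2311.12334.

\bibitem{KKK} K.~Kim, T.~Kim, and S.~Kwon, \emph{Construction of smooth chiral finite-time blow-up solutions to Calogero--Moser derivative nonlinear Schr\"odinger equation}, Mem. Amer. Math. Soc., to appear.

\bibitem{Krichever} I.~M. Krichever, \emph{Rational solutions of the Kadomtsev--Petviashvili equation and integrable systems of $N$ particles on a line}, Funct. Anal. Appl. \textbf{12} (1978), 59--61.

\bibitem{Moser} J.~Moser, \emph{Three integrable Hamiltonian systems connected with isospectral deformations}, Adv. Math. \textbf{16} (1975), 197--220.

\bibitem{OP} M.~A. Olshanetsky and A.~M. Perelomov, \emph{Classical integrable finite-dimensional systems related to Lie algebras}, Phys. Rep. \textbf{71} (1981), 313--400.

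\bibitem{Poly} A.~P. Polychronakos, \emph{Waves and solitons in the continuum limit of the Calogero--Sutherland model}, Phys. Rev. Lett. \textbf{74} (1995), 5153--5157.

\bibitem{SAX} M.~Stone, I.~Anduaga, and L.~Xing, \emph{The classical hydrodynamics of the Calogero--Sutherland model}, J. Phys. A \textbf{41} (2008), 275401.

\bibitem{Sutherland} B.~Sutherland, \emph{Exact results for a quantum many-body problem in one dimension}, Phys. Rev. A \textbf{4} (1971), 2019--2021.

\bibitem{Wang} H.~Wang, \emph{Uniform-in-time approximation of Calogero--Moser particles by continuum multisolitons}, arXiv:2609.21314.

\bibitem{Wright} J.~D. Wright, \emph{Approximation of Calogero--Moser lattices by Benjamin--Ono equations}, arXiv:2312.09941.

\end{thebibliography}

\end{document}
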